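\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Dc}{\mathcal D}
\newcommand{\hV}{\widehat V}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
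\def\dbar{\,{\mathchar'26\mkern-12mud}}

\title[Lenard--Balescu equation from Newton's laws]{Derivation of the Lenard--Balescu equation from Newton's laws for a plasma with many charge components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lenard--Balescu equation is expected to govern the slow relaxation of a homogeneous plasma. Deriving it from Newton's laws requires following a chaotic flow over a diverging number of Lyapunov times. We consider particles on a flat torus that carry vector charges and interact through a fixed smooth potential. In the limit of many charge components, for isotropic data with a power-law tail in large dimension, we prove that the empirical velocity distribution converges to the solution of the nonlinear Lenard--Balescu equation throughout its lifespan. The dynamics is deterministic, autonomous, and reversible, no hierarchy is truncated, and screening is not assumed to be weak. The main observation is that the fastest particles provide a causal noise hidden in the self-generated field. Integrating by parts against it reduces exponential losses to polynomial ones, which dispersion then absorbs.
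\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A homogeneous gas with $N\gg1$ particles per unit volume and pair potential $\frac1NV$ feels no mean force, and its velocity density only changes on times of order $N$. Guernsey~\cite{Guernsey}, Lenard~\cite{Lenard}, and Balescu~\cite{Balescu} predicted that, in the corresponding slow time $\tau$, this density obeys
\begin{equation}\label{eq:LB}
\partial_\tau F=\nabla\cdot\int_{\R^d}B(v,v-v_*;F)\,\big(F_*\nabla F-F\nabla_*F_*\big)\,dv_*.
\end{equation}
Here stars denote evaluation at $v_*$, and the collision kernel and the dispersion function are
\begin{align}
B(v,v-v_*;F)&:=\int_{\R^d}(k\otimes k)\,\pi\hV(k)^2\,\frac{\delta(k\cdot(v-v_*))}{|\e(k,k\cdot v;F)|^2}\dbar k,\label{eq:B}\\
\e(k,\Omega;F)&:=1+\hV(k)\int_{\R^d}\frac{k\cdot\nabla F(v_*)}{\Omega-k\cdot v_*+i0}\,dv_*.\label{eq:eps}
\end{align}
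The function $\e$ encodes dynamical screening, and setting $\e=1$ gives the Landau equation. Following Penrose~\cite{Penrose}, we call $F$ \emph{stable} if $\e(k,\Omega;F)\ne0$ for all $k$ and all $\Im\Omega\ge0$.

\medskip
For smooth potentials, Duerinckx and Winter~\cite{DW} proved that~\eqref{eq:LB} is globally well-posed near Maxwellians and locally well-posed away from them; see also~\cite{Strain,JN}. Behind this Cauchy theory lies the question whether~\eqref{eq:LB} follows from Newton's laws, see~\cite{NVW}. The rigorous results in this direction are of three kinds.
\begin{enumerate}[$\bullet$]
\item For the true particle system, the Lenard--Balescu operator has been identified as the first correction to mean-field theory~\cite{D21,DSR}. This holds on times $t\le N^r$ with $r$ small, during which $F$ does not move.
\item For truncated BBGKY hierarchies, kinetic times were reached in~\cite{Winter}, with a Landau limit, and by Duerinckx and Le Bihan~\cite{DLB} for a tagged particle in large dimension, with an added diffusion and a linear limit.
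\item For a tagged particle in a given random field~\cite{KP}, or in a gas whose particles do not interact with one another~\cite{BLB}, the linear Landau equation has been derived.
\end{enumerate}
To our knowledge, the nonlinear equation~\eqref{eq:LB} has not been obtained on its own timescale from a classical Hamiltonian system.

\medskip
The obstruction is chaos. If velocities diffuse at a rate $\alpha\ll1$, positions depart from free flight after a time $\alpha^{-1/3}$, and nearby trajectories are expected to separate exponentially on the same scale. The kinetic time $\alpha^{-1}$ thus contains $\alpha^{-2/3}$ Lyapunov times. This contrasts with the Boltzmann--Grad limit~\cite{DHM}, where a particle undergoes a bounded number of collisions per unit kinetic time. In addition, screening gives the force field a memory of infinite range, so that there is no independence in time to start from.

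\medskip
We overcome this obstruction for particles whose charges have many components. Given $\alpha\in(0,1)$, $L\ge1$, and a number $n$ of particles, set $N:=nL^{-d}$ and $m:=\lfloor\alpha N\rfloor$. Each particle has a position $x_i\in(\R/L\mathbb Z)^d$, a velocity $v_i\in\R^d$, and a constant charge $q_i\in\R^m$. The dynamics is
\begin{equation}\label{eq:Newton}
\dot x_i=v_i,\qquad\dot v_i=-\frac1N\sum_{j\ne i}(q_i\cdot q_j)\,\nabla V_L(x_i-x_j),\qquad1\le i\le n,
\end{equation}
where $V_L$ is the $L$-periodization of $V$. This is the flow of the Hamiltonian
\[\frac12\sum_i|v_i|^2+\frac1N\sum_{i<j}(q_i\cdot q_j)V_L(x_i-x_j).\]
Randomness enters only through the initial data: all positions, velocities, and charges are independent, with $x_i$ uniform, $v_i$ of density $F^\circ$, and $q_i$ standard Gaussian. Each of the $m$ components of the field is screened by the same function~\eqref{eq:eps} and contributes $\frac1N$ to the collision rate. Kinetic theory therefore predicts~\eqref{eq:LB} for $\tau=\alpha t$. The usual neutral plasma corresponds to $m=1$ and $q_i=\pm1$.

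Let $\Xc^s$ be the space of radial functions $F$ with $\jb v^{d/2+1}F\in H^s(\R^d)$. We assume the following.
\begin{enumerate}[(A1)]
\item $V\ne0$ is radial, $\hV\ge0$, and $\hV\in C_c^\infty(\R^d\setminus\{0\})$.
\item $F^\circ\in\Xc^2$ is a probability density with $\int|v|^2F^\circ<\infty$.
\item There are $a\in(2,3)$ and $c>0$ such that $F^\circ(v)\ge c|v|^{-d-a}$ for large $|v|$.
\end{enumerate}
By a \emph{stable solution} on $[0,T]$ we mean a solution $F\in C([0,T];\Xc^0)\cap L^\infty([0,T];\Xc^2)$ of~\eqref{eq:LB} such that each $F_\tau$ is a stable probability density. We write $\dist$ for the bounded Lipschitz distance between probability measures.

\begin{theor}[Derivation of the Lenard--Balescu equation]\label{th:main}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and assume \emph{(A1)--(A3)}. Then~\eqref{eq:LB} has a unique maximal stable solution $F$ with initial data $F^\circ$, defined on an interval $[0,T_*)$ with $0<T_*\le\infty$. For every $T<T_*$, the solution of Newton's equations~\eqref{eq:Newton} satisfies
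\[\lim_{\alpha\downarrow0}\;\limsup_{L\uparrow\infty}\;\limsup_{n\uparrow\infty}\;\E\bigg[\sup_{0\le\tau\le T}\dist\Big(\frac1n\sum_{i=1}^n\delta_{v_i(\tau/\alpha)}\,,\,F_\tau\Big)\bigg]=0.\]
\end{theor}

The potential and the data are fixed as the limits are taken. No smallness is required of $V$, of $T$, or of the distance to equilibrium. In particular, an irreversible evolution is obtained with no source of randomization other than the interactions themselves. The tail in~(A3) may carry arbitrarily little mass and energy, which gives the following.

\begin{cor}[Data without a tail]\label{cor:gen}
Let $d\ge d_0$, assume \emph{(A1)--(A2)}, and let $F$ be a stable solution on $[0,T]$ with data $F^\circ$. There is a sequence of systems~\eqref{eq:Newton} with potential $V$, whose initial velocity densities converge to $F^\circ$ in $\Xc^2$, and whose empirical velocity measures at time $\tau/\alpha$ converge to $F_\tau$ in probability, uniformly for $\tau\in[0,T]$.
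\end{cor}

These results fall short of the full conjecture. The number $m$ of components tends to infinity before $\alpha\downarrow0$, with no rate. The dimension $d_0$ is very large, the data are isotropic, and $\hV$ is supported in an annulus. The scalar three-dimensional problem remains open.

\medskip
Large numbers of components are a classical device in physics, see~\cite{WBB,RS} for formal kinetic theories of vector models. At fixed $\alpha$, the limit $n\uparrow\infty$ reduces~\eqref{eq:Newton} to one particle moving in a self-consistent Gaussian field with a retarded friction. This effective dynamics is close in spirit to the random coupling model of Orszag and Kraichnan~\cite{OK}. Limits of this type are known as dynamical mean-field theory~\cite{BAG}. We justify ours in Section~\ref{sec:dmft} by the discretization method of Celentano, Cheng, and Montanari~\cite{CCM}.

The main difficulty is the subsequent limit $\alpha\downarrow0$. The effective dynamics has no noise term and has infinite memory. Its susceptibility is the expectation of a Jacobi field, for which pathwise bounds grow exponentially. We control it by a bootstrap with three ingredients.
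\begin{enumerate}[(i)]
\item Very fast particles move almost freely. Under~(A3) they force the covariance of the field to dominate, up to a power of $\alpha$, that of an integrated Brownian motion. Integration by parts in the manner of Bismut~\cite{Bismut} then bounds averaged Jacobi fields with only a polynomial loss (Section~\ref{sec:noise}).
\item Combined with the Furutsu--Novikov formula~\cite{Novikov}, this gives an approximate It\^o formula, from which~\eqref{eq:LB} is read off (Section~\ref{sec:kin}).
\item The same formula shows that particles rarely return near an earlier position. For isotropic data in large dimension, this gives enough decay of correlations to absorb the polynomial loss (Section~\ref{sec:decay}). Large dimension is also used, by different means, in~\cite{DLB}.
\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We set $\jb x:=(1+|x|^2)^{1/2}$, $\dbar k:=(2\pi)^{-d}dk$, $\Kc:=\operatorname{supp}\hV$, and $\nu:=\frac{d-1}2$.
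\item Two absolute constants $p\ge10$ and $P\ge40(p+1)$ are fixed in~\eqref{eq:p} and~\eqref{eq:P}. We take $d_0:=2P+7$, so that $\nu\ge P+3$.
\item Constants $C$, and those implicit in $\lesssim$, may depend on $d,V,F^\circ,T$ and on the order of the moments or derivatives involved. Other dependences are shown by subscripts or announced.
\item The letter $\kappa$ denotes an exponent that may change from line to line. It is \emph{absolute}: it depends neither on the data nor on $d,p,P$, nor on the order of any moment.
\item $\E_0$ is the expectation given the initial velocity $v_0$ of the effective particle, and $\|\cdot\|_q$ is the corresponding $L^q$ norm. Bounds on these are uniform in $v_0$ unless $v_0$ appears in them.
\end{enumerate}

\section{Well-posedness for isotropic data}\label{sec:pde}
We first express the coefficients of~\eqref{eq:LB} as time integrals, which is how they will arise from the particle dynamics. For $k\in\Kc$, let $J_k(x)$ be the average of $e^{ik'\cdot x}$ over $|k'|=|k|$. Since $\Kc$ is compact and avoids the origin, stationary phase gives, for all $j\ge0$ and all bounded radial $\varphi$,
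\begin{equation}\label{eq:Bessel}
|\nabla^jJ_k(x)|\lesssim\jb x^{-\nu},\qquad\Big|\nabla^j\int_\Kc\varphi(k)e^{ik\cdot x}\dbar k\Big|\lesssim\jb x^{-\nu}\sup|\varphi|.
\end{equation}
For a radial measure $\mu$, define convolution kernels in the time lag $\ell\in\R$ by
\begin{gather*}
K^\mu_k(\ell):=\widehat\mu(\ell k),\qquad\chi_k^\mu(\ell):=|k|^2\ell_+\widehat\mu(\ell k),\\
1+R_k^\mu:=(1+\hV\chi_k^\mu)^{-1},\qquad\Gamma_k^\mu:=\hV^2(1+R_k^\mu)K_k^\mu(1+R_k^\mu)^*.
\end{gather*}
Kernels are identified with integral operators, and $R^\mu$ is the causal resolvent. We call $\mu$ \emph{$A$-regular} if $|K_k^\mu|+|\chi_k^\mu|\le A\jb\ell^{-p}$ and $|R_k^\mu|\le A\jb\ell^{1-p}$ for all $k\in\Kc$. In that case we set
\begin{align*}
D[\mu](v)&:=\int_0^\infty\!\!\int(k\otimes k)\,\Gamma^\mu_k(\ell)\,e^{i\ell k\cdot v}\dbar k\,d\ell,\\
b[\mu](v)&:=-\int_0^\infty\!\!\int ik\hV(k)R^\mu_k(\ell)\,e^{i\ell k\cdot v}\dbar k\,d\ell.
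\end{align*}

\begin{lem}[Coefficients]\label{lem:coef}$ $
\begin{enumerate}[(i)]
\item An $A$-regular probability measure $\mu$ is stable, $D[\mu]$ is nonnegative, and
\[|\nabla^jD[\mu](v)|+|\nabla^jb[\mu](v)|\lesssim_A\jb v^{-1},\qquad j\le3.\]
At least $d-1$ eigenvalues of $D[\mu](v)$ are $\gtrsim_A\int|v-v_*|^{-1}\mu(dv_*)$. For $A$-regular $F\in\Xc^2$, the right-hand side of~\eqref{eq:LB} equals $\nabla\cdot(D[F]\nabla F-b[F]F)$.
\item Each compact set of stable elements of $\Xc^0$ has a neighborhood on which, uniformly, $|K^F_k|+|\chi^F_k|+|R^F_k|\lesssim\jb\ell^{-p}$ and
\[\jb v\big(|\nabla^j(D[F]-D[F'])|+|\nabla^j(b[F]-b[F'])|\big)\lesssim\|F-F'\|_{\Xc^0},\qquad j\le3.\]
\item A probability density in $\Xc^0$ with unbounded support is stable.
\end{enumerate}
\end{lem}

\begin{proof}
We take the three items in turn.

\step1 Proof of~(i).\\
We have $|\Gamma_k^\mu|\lesssim_A\jb\ell^{1-p}$. The upper bounds then follow from~\eqref{eq:Bessel} and
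\begin{equation}\label{eq:1v}
\int_0^\infty\jb\ell^{-2}\jb{\ell v}^{-\nu}d\ell\lesssim\jb v^{-1}.
\end{equation}
An integration by parts in $v$ gives $\e(k,\Omega;\mu)=1+\hV\int_0^\infty\chi^\mu_k(\ell)e^{i\Omega\ell}d\ell$, which we use as the definition of $\e$ for measures. The transform of $1+R_k^\mu$ is thus $1/\e$, so $|\e|\simeq_A1$ on $\Im\Omega\ge0$. Using the symmetry $k\mapsto-k$, we find
\[D[\mu](v)=\int B(v,v-v_*;\mu)\,\mu(dv_*),\qquad b[\mu](v)=\int k\hV(k)\,\Im\frac1{\e(k,k\cdot v;\mu)}\dbar k.\]
By the Plemelj formula, the last expression is $\int B\,\nabla_*F_*\,dv_*$ when $\mu=F$.

Finally, since $V$ is radial, $B(v,z;\mu)\gtrsim_A|z|^{-1}(\Id-\frac{z\otimes z}{|z|^2})$. Set $z=v-v_*$ and $I:=\int|z|^{-1}d\mu$. The $\mu$-integral of the last matrix has trace $(d-1)I$ and norm at most $I$. Its second smallest eigenvalue is therefore at least $I/2$.

\step2 Proof of~(ii).\\
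Since $2\nu<d$, the bound~\eqref{eq:Bessel} yields
\[|\widehat F(\ell k)|=\Big|\int J_k(\ell v)F(v)\,dv\Big|\lesssim\jb\ell^{-\nu}\|F\|_{\Xc^0}.\]
Hence $(k,F)\mapsto\hV\chi_k^F$ is continuous with values in the convolution algebra $L^1(\R^+,\jb\ell^pd\ell)$. By the weighted Wiener lemma~\cite[Chapter~4]{GLS}, the resolvent of an element of this algebra belongs to it as soon as one plus its Laplace transform has no zero in the closed half-plane. Inversion is continuous, so $R^F_k$ is bounded in the algebra near any compact stable set. The pointwise bound follows from $R=-\hV\chi-\hV\chi R$. The Lipschitz bound follows from $R-R'=-(1+R)\hV(\chi-\chi')(1+R')$, together with~\eqref{eq:Bessel} and~\eqref{eq:1v}.

\step3 Proof of~(iii).\\
This is classical. The one-dimensional marginal of $F$ is
\[\rho(u)=c_d\int_{|u|}^\infty F(s)(s^2-u^2)^{(d-3)/2}s\,ds,\]
so $u\rho'(u)<0$ for $u\ne0$. Moreover $\e(k,|k|z;F)=1+\hV(k)\int\frac{|u\rho'(u)|}{u^2-z^2}du$. This is at least $1$ for $z\in i\R^+$. If $\hV(k)>0$, it has nonzero imaginary part elsewhere in the closed upper half-plane.
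\end{proof}

\begin{prop}[Well-posedness]\label{prop:wp}
A stable probability density $F^\circ\in\Xc^2$ generates a unique maximal stable solution $F$, on some interval $[0,T_*)$. Let $T<T_*$. Then $F$ is Lipschitz on $[0,T]$ with values in $\Xc^0$. Data close to $F^\circ$ in $\Xc^2$ generate stable solutions on $[0,T]$ that are close to $F$ in $\Xc^0$. Moreover, $F$ is the only weakly continuous path of $A$-regular probability measures on $[0,T]$, for any $A$, that starts at $F^\circ$ and solves
\begin{equation}\label{eq:weak}
\frac d{d\tau}\int\varphi\,d\mu_\tau=\int\Big(\nabla\cdot(D[\mu_\tau]\nabla\varphi)+b[\mu_\tau]\cdot\nabla\varphi\Big)d\mu_\tau,\qquad\varphi\in C_c^\infty(\R^d).
\end{equation}
\end{prop}

\begin{proof}
We use the standard theory of degenerate parabolic equations~\cite{OR}, \cite[Section~3.2]{SV}. Let $D\ge0$ and $b$ be rotation covariant, continuous in time, and bounded in $C^3_b$. Then $\partial_\tau G=\nabla\cdot(D\nabla G-bG)$ preserves probability densities and propagates the $\Xc^0$ and $\Xc^2$ norms with at most exponential growth. By duality with the backward equation, it has only one weakly continuous probability solution for given data.

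Two such solutions $G,G'$, with coefficients $(D,b)$ and $(D',b')$, satisfy
\[\partial_\tau\|G-G'\|_{\Xc^0}\lesssim\|G-G'\|_{\Xc^0}+\|(D-D',b-b')\|_{C^1_b}\|G'\|_{\Xc^2},\]
and $\|\partial_\tau G\|_{\Xc^0}\lesssim\|G\|_{\Xc^2}$. By Lemma~\ref{lem:coef}(ii), Picard iteration converges for short times, and Gronwall's lemma gives uniqueness and continuous dependence. If $\mu$ is an $A$-regular solution of~\eqref{eq:weak}, the linear theory applies to its coefficients by Lemma~\ref{lem:coef}(i). Thus $\mu$ is a stable solution, and $\mu=F$.
\end{proof}

From now on we assume (A1)--(A3) and fix $T<T_*$. All time intervals $[0,t_*]$ below satisfy $t_*\le T/\alpha$.

\section{Limit of many components}\label{sec:dmft}
In this section $\alpha$ is fixed, and we describe the limit of~\eqref{eq:Newton} as $n\uparrow\infty$ and then $L\uparrow\infty$.

Consider bounded kernels $K_k(t,s)$ and $\chi_k(t,s)$ on $\Kc\times[0,t_*]^2$, both conjugated under $k\mapsto-k$, with $K_k$ nonnegative definite and $\chi_k(t,s)=0$ for $t\le s$. Define
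\begin{gather}
1+R_k:=(1+\hV\chi_k)^{-1},\qquad\Gamma_k:=\hV^2(1+R_k)K_k(1+R_k)^*,\label{eq:RG}\\
\begin{aligned}
\Sigma(t,s,x)&:=\int(k\otimes k)\,\Gamma_k(t,s)\,e^{ik\cdot x}\dbar k,\\
\Rc(t,s,x)&:=-\int ik\hV(k)R_k(t,s)\,e^{ik\cdot x}\dbar k.
\end{aligned}\label{eq:SR}
\end{gather}
Let $\Ec$ be the centered Gaussian gradient field with $\E[\Ec(t,x)\otimes\Ec(s,x')]=\Sigma(t,s,x-x')$, and let $v_0\sim F^\circ$ be independent of it. The \emph{effective particle} solves
\begin{equation}\label{eq:y}
\ddot y_t=\sqrt\alpha\,\Ec(t,y_t)+\alpha\int_0^t\Rc(t,s,y_t-y_s)\,ds,\qquad y_0=0,\quad\dot y_0=v_0.
\end{equation}
We write $v_t:=\dot y_t$ and denote its law by $f_t$. The linearization of~\eqref{eq:y} is
\begin{equation}\label{eq:lin}
\mathcal L\eta(t):=\ddot\eta_t-\sqrt\alpha\,\nabla\Ec(t,y_t)\eta_t-\alpha\int_0^t\nabla\Rc(t,s,y_t-y_s)(\eta_t-\eta_s)\,ds.
\end{equation}
The matrix $G(t,s)$ is the response to an impulse at time $s$: it vanishes for $t\le s$ and solves $\mathcal LG(\cdot,s)=\delta_s\Id$. The \emph{effective system} is the fixed-point problem $(K,\chi)=\Tc(K,\chi)$, that is,
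\begin{equation}\label{eq:fix}
K_k(t,s)=\E\big[e^{-ik\cdot(y_t-y_s)}\big],\qquad\chi_k(t,s)=\E\big[k\cdot G(t,s)k\;e^{-ik\cdot(y_t-y_s)}\big].
\end{equation}

We also need a discrete version $\Tc_{L,h}$, for $L<\infty$ and $h>0$. Set $\ul t:=h\lfloor t/h\rfloor$. Kernels are now constant on the cells of the time grid. In~\eqref{eq:SR} the integral is replaced by $L^{-d}\sum_k$ over $k\in\frac{2\pi}L\mathbb Z^d$. On the right-hand sides of~\eqref{eq:y} and~\eqref{eq:fix} the times $t,s$ are replaced by $\ul t,\ul s$, and the impulse is $h^{-1}1_{[\ul s,\ul s+h)}$. The discrete fixed-point problem is an explicit recursion.

\begin{lem}[Field along the path]\label{lem:field}
Assume $|\Gamma_k|+|R_k|\le A$. There are random variables $Y_t,Z_t$ such that
\[\sum_{j\le3}|\nabla^j\Ec(t,tv_0+x)|\le Y_t\sqrt{\log(2+|x|)},\qquad\sum_{j\le3}|\nabla^j\Ec(t,y_t)|\le Z_t,\]
and
\[\E_0e^{Y_t^2/C_A}\le2,\qquad\E_0e^{Z_t/(C_A\log(2/\alpha))}\le2,\qquad\E_0e^{q\int_0^{t_*}Z_t\,dt}\lesssim_{A,\alpha}1\]
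for all $q<\infty$. The same holds in the discrete setting, uniformly in $L$ and $h$.
\end{lem}

\begin{proof}
All spatial derivatives of $\Ec$ have bounded variance. By the Sobolev inequality their suprema on a unit cube have Gaussian tails, and a union bound over cubes gives $Y_t$. Set $\bar Y:=\alpha\int_0^{t_*}Y_t\,dt$ and $z_*:=\sup_t|y_t-tv_0|$. By~\eqref{eq:y},
\[z_*\lesssim_A\alpha^{-2}\big(1+\bar Y\sqrt{\log(2+z_*)}\big),\]
hence $z_*\lesssim_A\alpha^{-3}(1+\bar Y)^2$. We may thus take $Z_t:=C_AY_t(\log\frac2\alpha+\log(2+\bar Y))^{1/2}$. The moment bounds follow from $Z_t\lesssim_AY_t^2+\bar Y+\log\frac2\alpha$ and $\int Z_t\,dt\lesssim_{A,\alpha}(1+\bar Y)^{3/2}$.
\end{proof}

\begin{lem}[Solvability and approximation]\label{lem:solv}
The effective system has a unique local continuous solution. It is radial in $k$, and it extends as long as $\chi$ remains bounded. If it exists on $[0,t_*]$, then the discrete kernels converge to it uniformly as $(L,h)\to(\infty,0)$, and the discrete laws of $v_t$ converge to $f_t$, uniformly in $t$.
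\end{lem}

\begin{proof}
We prove a stability estimate and then draw its consequences.

\step1 Stability.\\
Each entry of $\Tc(K,\chi)$ at times $\le t$ is the expectation of a functional $\Psi$ of $(\Ec,\Rc)$, and so is $\int\varphi\,df_t$ for $\varphi\in C_b^2$. Differentiate~\eqref{eq:y} and~\eqref{eq:lin}, and use Gronwall's lemma. The second derivative of $\Psi$ in two directions $\Ec_1,\Ec_2$ is an integral over $(s,s')\in[0,t]^2$ of products $\nabla^j\Ec_1(s,y_s)\,\nabla^{j'}\Ec_2(s',y_{s'})$, with $j,j'\le2$. Its coefficients are bounded by $\Lambda:=C\exp(C\int Z)$. The derivative in $\Rc$ is a double integral of the same kind. By Lemma~\ref{lem:field}, all moments of $\Lambda$ are bounded.

Given two pairs of kernels bounded by $A$, interpolate through $\sqrt\theta\,\Ec+\sqrt{1-\theta}\,\Ec'$, with independent fields, and through $\theta\Rc+(1-\theta)\Rc'$. Gaussian integration by parts gives
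\begin{multline}\label{eq:interp}
|\E\Psi-\E\Psi'|\lesssim_{A,\alpha}\sup_\theta\sum_{j\le4}\iint_{[0,t]^2}\E\Big[\Lambda\big(|\nabla^j(\Sigma-\Sigma')|\\
+|\nabla^j(\Rc-\Rc')|\big)(s,s',y_s-y_{s'})\Big]ds\,ds',
\end{multline}
where $y$ and $\Lambda$ refer to the interpolated equation. Let $|\cdot|_t$ be the supremum norm on $\Kc\times[0,t]^2$. The map~\eqref{eq:RG} is causal and locally Lipschitz in this norm, so
\begin{equation}\label{eq:Lip}
|\Tc(K,\chi)-\Tc(K',\chi')|_t\lesssim_{A,\alpha}\int_0^t|(K,\chi)-(K',\chi')|_s\,ds.
\end{equation}
The same argument applies to $\Tc_{L,h}$, uniformly in $L$ and $h$.

\step2 Conclusion.\\
The map $\Tc$ sends bounded sets of kernels to equicontinuous ones and preserves radial symmetry, and $|K|\le1$ on its range. Existence, uniqueness, and continuation thus follow from~\eqref{eq:Lip} by Picard iteration.

Let $(K,\chi)$ be the solution, and insert its restriction to the grid into $\Tc_{L,h}$. As $(L,h)\to(\infty,0)$, the resulting functions $\Sigma,\Rc$ differ from the grid restrictions of the continuous ones by Riemann-sum errors. These errors and their $x$-derivatives are bounded and tend to zero locally uniformly. By~\eqref{eq:interp} and dominated convergence they contribute $o(1)$. Next, in the fixed continuous field $\Ec$, the discretized $y$ and $G$ converge uniformly as $h\downarrow0$, almost surely and with bounded moments for $G$. Hence $(K,\chi)$ solves the discrete system up to $o(1)$. The discrete form of~\eqref{eq:Lip} and Gronwall's lemma give convergence of the kernels, and then of the laws.
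\end{proof}

We use the following state evolution theorem. It is~\cite[Theorem~1]{JM} combined with the change of variables of~\cite{CMW,CCM}, where dependence on several past iterates is handled by stacking them; see also the main theorem of~\cite{GTMKZ}.

\begin{prop}[State evolution]\label{prop:SE}
Let $\mathsf Q\in\R^{n\times m}$ have independent $\mathcal N(0,\frac1n)$ entries, with $m/n\to\delta\in(0,\infty)$. Let $z_1,\ldots,z_n$ be i.i.d.\ copies of a square-integrable vector $z$, independent of $\mathsf Q$. For finitely many steps $j$, define matrices of fixed width by
\[\rho^j=\mathsf Q^\top e^j,\qquad w^j=\mathsf Q\rho^j,\qquad e^j_i=\mathsf e_j(z_i,w_i^0,\ldots,w_i^{j-1}),\]
where $i$ labels rows and $\mathsf e_j$ is smooth, bounded, and Lipschitz. Then the empirical law of $(z_i,w_i^0,\ldots,w_i^j)$ converges in probability, in quadratic Wasserstein distance, to the law of $(z,w^0,\ldots,w^j)$ defined by $e^j=\mathsf e_j(z,w^0,\ldots,w^{j-1})$ and
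\[\rho^j=\zeta^j+\sum_{l<j}\E\Big[\frac{\partial e^j}{\partial\xi^l}\Big]\rho^l,\qquad w^j=\xi^j+\delta\sum_{l\le j}\frac{\partial\rho^j}{\partial\zeta^l}e^l.\]
Here $z,\zeta,\xi$ are independent, and $\zeta,\xi$ are centered Gaussian with covariances $\E[e^j\otimes e^l]$ and $\delta\,\E[\rho^j\otimes\rho^l]$, respectively.
\end{prop}

\begin{prop}[Convergence to the effective system]\label{prop:dmft}
If the effective system has a solution on $[0,T/\alpha]$, then the solution of~\eqref{eq:Newton} satisfies
\[\lim_{L\uparrow\infty}\limsup_{n\uparrow\infty}\E\Big[\sup_{t\le T/\alpha}\dist\Big(\frac1n\sum_i\delta_{v_i(t)},f_t\Big)\Big]=0.\]
\end{prop}

\begin{proof}
Let $\mathsf Q$ have rows $n^{-1/2}q_i$, so that $\delta=\alpha L^{-d}$. Since $\nabla V_L(0)=0$, the force in~\eqref{eq:Newton} is
\[\mathsf F_i(x)=-\sum_{k\in\frac{2\pi}L\mathbb Z^d}ik\hV(k)e^{ik\cdot x_i}w_{k,i}(x),\qquad w_k(x):=\mathsf Q\mathsf Q^\top\big(e^{-ik\cdot x_j}\big)_{j\le n},\]
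and the sum is finite. Let $\mathsf F'$ be obtained by multiplying $w_{k,i}$ by a smooth cutoff equal to $1$ on $|w_{k,i}|\le M'$. Let $x'$ solve $\ddot x'(t)=\mathsf F'(x'(\ul t))$, with the same initial data.

\step1 Limit of the scheme.\\
Proposition~\ref{prop:SE} applies to $x'$, taking as $z_i$ the initial data and as $e^j$ the real and imaginary parts of $e^{-ik\cdot x'(jh)}$. The limiting recursion has finitely many steps. By induction and dominated convergence, it converges as $M'\uparrow\infty$ to the recursion without cutoff, which we now identify.

The law is invariant under the translations $x\mapsto x+x^*$, $\xi_k\mapsto e^{-ik\cdot x^*}\xi_k$. All covariances and mean derivatives are therefore diagonal in $k$. A change in $\xi_k$ at time $s$ produces the force $-ik\hV(k)e^{ik\cdot x(s)}$, so
\[\E\Big[\frac{\partial e_k(t)}{\partial\xi_k(s)}\Big]=-h\hV(k)\chi_k(t,s).\]
Hence $\rho_k=(1+R_k)\zeta_k$ and $w_k=\xi_k+\delta(1+R_k)e_k$. The term $\delta e_k$ exerts no force since $\sum_kk\hV(k)=0$. The term $\delta R_ke_k$ gives the friction in~\eqref{eq:y}, and $\xi$ gives the field $\sqrt\alpha\,\Ec$. The recursion is thus exactly the discrete effective system. By Lemma~\ref{lem:solv}, for $L$ large and $h$ small, each $w_k$ is the sum of a bounded variable and a Gaussian of bounded variance, uniformly in $h$.

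\step2 Comparison with the flow.\\
Write $|x|_n^2:=\frac1n\sum|x_i|^2$. With probability tending to one, $\|\mathsf Q\|\le3$ and $|v(0)|_n\lesssim1$. On this event the forces are bounded in $|\cdot|_n$, and for $1\le M\le M'$,
\[|\mathsf F(x)-\mathsf F'(x')|_n\lesssim_LM|x-x'|_n+\sum_k\big|w_k(x')1_{|w_k(x')|>M}\big|_n.\]
By Step~1, at grid times the last term is asymptotically $\lesssim_{L,\alpha}e^{-cM^2}$, with $c>0$ independent of $h$. Gronwall's lemma gives, in probability as $n\uparrow\infty$ and then $M'\uparrow\infty$,
\[\sup_{t\le T/\alpha}|\dot x(t)-\dot x'(t)|_n\le Ce^{CM}\big(h+e^{-cM^2}\big)+o(1),\]
where $C$ depends on $L$ and $\alpha$. Let $h\downarrow0$, then $M\uparrow\infty$, then $L\uparrow\infty$, and use Lemma~\ref{lem:solv}. Uniformity in $t$ holds because the velocities are Lipschitz in time in the norm $|\cdot|_n$.
\end{proof}

\section{Hidden noise and integration by parts}\label{sec:noise}
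We now study the effective system as $\alpha\downarrow0$. Its kernels are real and radial in $k$. Averaging~\eqref{eq:fix} over spheres, we get
\begin{equation}\label{eq:rad}
K_k(t,s)=\E J_k(y_t-y_s),\qquad\chi_k(t,s)=-\E\big[G(t,s):\nabla^2J_k(y_t-y_s)\big].
\end{equation}
As $F^\circ$ has finite energy, both kernels have two continuous $t$-derivatives. For $\chi$ this is understood on $s\le t$, with $\chi_k(t,t)=0$ and $\partial_t\chi_k(t,t)=|k|^2$.

Our bootstrap hypothesis is that the solution exists on $[0,t_*]$ and satisfies there, for $k\in\Kc$ and $j\le2$,
\begin{equation}\tag{H}\label{H}
\begin{gathered}
|\partial_t^jK_k(t,s)|+|\partial_t^j\chi_k(t,s)|\le A\alpha^{-j}\jb{t-s}^{-p},\\
|R_k(t,s)|\le A\jb{t-s}^{1-p}.
\end{gathered}
\end{equation}
\emph{Until the end of the paper we assume~\eqref{H} and that $\alpha$ is small enough depending on $A$. Constants may depend on $A$, except those denoted by $C_0$.} We set
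\[r:=\alpha^{1/10},\qquad t_0:=\alpha^{-1/10}.\]

\begin{lem}[Basic bounds]\label{lem:basic}
For $j\le2$, $l\ge0$, and $q<\infty$,
\begin{gather}
|\partial_t^jR_k(t,s)|+|\partial_s^j\Gamma_k(t,s)|\lesssim\alpha^{-2}\jb{t-s}^{1-p},\qquad|\Gamma_k(t,s)|\lesssim\jb{t-s}^{1-p},\label{eq:ker}\\
|\nabla^l\Sigma(t,s,x)|+|\nabla^l\Rc(t,s,x)|\lesssim\jb{t-s}^{1-p}\jb x^{-\nu},\label{eq:SRb}\\
\|\ddot y_t\|_q\lesssim1,\qquad\big\|\sup_t|v_t-v_0|\big\|_q\lesssim\alpha^{-2/3},\qquad\|(\partial_t\nabla\Ec)(t,y_t)\|_q\lesssim\alpha^{-\kappa}.\label{eq:mom}
\end{gather}
In addition, there are random variables $\Theta_t$ with $\|\Theta_t\|_q\lesssim\alpha^{2/7}$ such that, for $0\le t-s\le t_0$,
\begin{equation}\label{eq:short}
|y_t-y_s-(t-s)v_t|+\int_s^t|\partial_u^2G(u,s)|\,du\le\Theta_t,\qquad\|\partial_t^2G(t,s)\|_q\lesssim1.
\end{equation}
\end{lem}

\begin{proof}
Differentiating $R=-\hV\chi-\hV\chi R$ and~\eqref{eq:RG}, and using the symmetry of $K$, we get~\eqref{eq:ker}. Then~\eqref{eq:SRb} follows from~\eqref{eq:Bessel}. Consequently $|\ddot y_t|\lesssim\sqrt\alpha Z_t+\alpha$, and Lemma~\ref{lem:field} gives the first two bounds in~\eqref{eq:mom}. Next, $|\partial_t\partial_sK|\lesssim\sup_t\E|v_t|^2\lesssim\alpha^{-\kappa}$, hence $|\partial_t\partial_s\Gamma|\lesssim\alpha^{-\kappa}$. The proof of Lemma~\ref{lem:field}, applied to $\partial_t\Ec$, gives the third bound.

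Set $\Xi_t:=t_0\int_{(t-t_0)_+}^t(\sqrt\alpha Z_u+\alpha)\,du$. The first term in~\eqref{eq:short} is $\lesssim\Xi_t$. By~\eqref{eq:lin},
\[|\partial_u^2G(u,s)|\lesssim(\sqrt\alpha Z_u+\alpha)\,t_0\sup_{s\le u'\le u}|\partial_{u'}G(u',s)|,\]
so the second term is at most $C(e^{C\Xi_t}-1)$. By Lemma~\ref{lem:field}, $\Xi_t$ has exponential tails on the scale $\alpha^{3/10}\log\frac2\alpha$. This proves~\eqref{eq:short}.
\end{proof}

The next lemma is the only place where~(A3) is used in an essential way. Let $\Hc$ be the space $H^2(0,t_*)$ with the norm
\[\|g\|_\Hc^2:=|g(0)|^2+|\dot g(0)|^2+\int_0^{t_*}|\ddot g|^2.\]
Its reproducing kernel is $\Gamma^0(t,s):=1+ts+\int_0^{t\wedge s}(t-u)(s-u)\,du$.

\begin{lem}[Hidden noise]\label{lem:floor}
There is $\lambda\gtrsim\alpha^\kappa$ such that $\Gamma_k\ge\lambda^2\hV(k)^2\Gamma^0$ in the sense of quadratic forms, for all $k\in\Kc$.
\end{lem}

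\begin{proof}
We show that every function in $\Hc$ is a superposition of the signals emitted by fast particles.

\step1 Fast particles are almost free.\\
Fix $v_0=w$ with $|w|\ge1$. Set $z_t:=y_t-tw$ and $\sigma(t,w):=\E_0[e^{-ik\cdot z_t}]-1$. We claim that
\begin{equation}\label{eq:fast}
\|\sigma(\cdot,w)\|_{C^2([0,t_*])}\lesssim\alpha^{-\kappa}|w|^{-1/2}.
\end{equation}
Consider $S(t,x):=\int_0^t\Ec(s,sw+x)\,ds$. By~\eqref{eq:SRb}, each of its spatial derivatives has variance
\[\lesssim\iint_{[0,t]^2}\jb{(s-s')w}^{-\nu}ds\,ds'\lesssim(\alpha|w|)^{-1}.\]
By the Sobolev inequality, $\sup_x\jb x^{-1}(|S|+|\nabla S|)(t,x)$ has all its $L^q$ norms $\lesssim(\alpha|w|)^{-1/2}$. Now write
\begin{gather*}
\int_0^t\Ec(s,y_s)\,ds=S(t,z_t)-\int_0^t\nabla S(s,z_s)\,\dot z_s\,ds,\\
\int_0^t|\Rc(t,s,y_t-y_s)|\,ds\lesssim\int_0^t\frac{\jb{z_t-z_s}^2}{\jb{(t-s)w}^2}\,ds\lesssim|w|^{-1}\sup_s\jb{z_s}^2.
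\end{gather*}
On the right-hand sides we use the crude bound $\|\sup(|z|+|\dot z|)\|_q\lesssim\alpha^{-\kappa}$, which follows from~\eqref{eq:mom}. Equation~\eqref{eq:y} then yields
\[\|z_t\|_q+\|\dot z_t\|_q\lesssim\alpha^{-\kappa}|w|^{-1/2}.\]
This bounds $\sigma$, $\partial_t\sigma$, and all terms in $\partial_t^2\sigma$ except $\E_0[\Ec(t,y_t)e^{-ik\cdot z_t}]$. As $\E_0\Ec(t,tw)=0$, this last term is $\lesssim\E_0[Y_t\jb{z_t}|z_t|]$, and~\eqref{eq:fast} follows.

\step2 For $g\in\Hc$ there is $\zeta=\zeta(v_0)$ with $g(t)=\E[\zeta e^{-ik\cdot y_t}]$ and $\E|\zeta|^2\lesssim\alpha^{-\kappa}\|g\|^2_\Hc$.\\
Extend $g$ to $\R$, linearly in $g$, in such a way that
\[g(t)=\int\widehat g(\Omega)e^{-i\Omega t}d\Omega,\qquad\int|\widehat g|^2\jb\Omega^4d\Omega\lesssim\alpha^{-\kappa}\|g\|_\Hc^2.\]
Let $U(\Omega):=\alpha^{-\kappa_1}\jb\Omega^{4/(a+1)}$, with $\kappa_1$ to be chosen. Let $w^\perp$ be the component of $w$ orthogonal to $k$, and define
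\[\vartheta(w):=c_d|k|\,U^{1-d}\,1_{U\le|w^\perp|\le2U},\qquad U=U(k\cdot w).\]
We choose $c_d$ so that $\int\vartheta(w)\varphi(k\cdot w)\,dw=\int\varphi(\Omega)\,d\Omega$ for all $\varphi$. Since $a<3$, we have $|w|\simeq U$ on the support of $\vartheta$. Set $\zeta_g:=\widehat g(k\cdot v_0)\vartheta(v_0)/F^\circ(v_0)$. By~(A3),
\[\E|\zeta_g|^2\lesssim\int|\widehat g|^2U^{1-d}U^{d+a}d\Omega\le\alpha^{-4\kappa_1}\int|\widehat g|^2\jb\Omega^4d\Omega.\]
Moreover,
\[\E[\zeta_ge^{-ik\cdot y_t}]=g(t)+\mathcal Ng(t),\qquad\mathcal Ng(t):=\int\widehat g(k\cdot w)\,\vartheta(w)\,e^{-itk\cdot w}\sigma(t,w)\,dw.\]
Again because $a<3$, we have $\int U^{-1}d\Omega\lesssim\alpha^{\kappa_1}$. By~\eqref{eq:fast} and the Cauchy--Schwarz inequality,
\[\|\mathcal Ng\|_\Hc\lesssim\alpha^{-\kappa}\int|\widehat g|\jb\Omega^2U^{-1/2}d\Omega\lesssim\alpha^{\kappa_1/2-\kappa}\|g\|_\Hc,\]
with $\kappa$ independent of $\kappa_1$. Taking $\kappa_1:=2\kappa+2$ gives $\|\mathcal N\|\le\frac12$. The claim follows by inverting $1+\mathcal N$.

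\step3 Conclusion.\\
By~\eqref{H}, the operator $1+\hV\chi_k$ has norm $\lesssim\alpha^{-\kappa}$ on $\Hc$. Apply Step~2 to $(1+\hV\chi_k)g$ and set $e_k(t):=e^{-ik\cdot y_t}$. We obtain $g=\E[\zeta(1+R_k)e_k]$ with $\E|\zeta|^2\le\lambda^{-2}\|g\|^2_\Hc$, for some $\lambda\gtrsim\alpha^\kappa$. For any test function $\varphi$, therefore,
\[\lambda^2\hV^2\Big|\int\bar\varphi g\Big|^2\le\|g\|_\Hc^2\,\hV^2\,\E\Big|\int\bar\varphi\,(1+R_k)e_k\Big|^2=\|g\|_\Hc^2\,(\varphi,\Gamma_k\varphi).\]
The supremum of $|\int\bar\varphi g|^2$ over $\|g\|_\Hc\le1$ is $(\varphi,\Gamma^0\varphi)$.
\end{proof}

By a \emph{path functional} we mean a $C^1$ function, of polynomial growth together with its gradient, of finitely many continuous linear forms in $y\in C^2([0,t_*])$. Given a forcing $\mathsf f$, we denote by $\delta_{\mathsf f}\Psi$ the derivative of such a functional $\Psi$ in the direction $\eta=\int G(\cdot,s)\mathsf f_s\,ds$, which solves $\mathcal L\eta=\mathsf f$. Pathwise bounds on $\eta$ are exponentially large. The next result shows that only a power of $\alpha$ survives averaging.

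\begin{prop}[Averaged response]\label{prop:ibp}
Let $q\ge2$ and $q':=\frac q{q-1}$. Let $\mathsf f$ be a process with paths in $H^2$, adapted to the filtration generated by $v_0$ and $\Ec$, and such that $\mathsf f_0$ and $\dot{\mathsf f}_0$ depend only on $v_0$. Assume that $\|\partial_s^j\mathsf f_s\|_{2q}\le\gamma\jb{v_0}^j$ for $j\le2$ and almost all $s$. Then every path functional satisfies
\[|\E_0[\delta_{\mathsf f}\Psi]|\lesssim\alpha^{-\kappa}\gamma\jb{v_0}^2\|\Psi\|_{q'}.\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:floor} we may realize the field as
\[\Ec=\Ec'-\lambda\nabla V*\Big(W^0+tW^1+\int_0^t(t-s)\,dW_s\Big).\]
Here $\Ec'$ is a Gaussian field, $W^0$ and $W^1$ are white noises on $\R^d$, and $W$ is a cylindrical Brownian motion on $L^2(\R^d)$. All of them are independent. The processes $y$ and $\mathsf f$ are adapted to the filtration $\sigma(v_0,\Ec',W^0,W^1,W_{\le t})$.

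Define the adapted $L^2(\R^d)$-valued process
\[H_t:=\frac d{\lambda\sqrt\alpha\,\|\nabla V\|_{L^2}^2}\,\mathsf f_t\cdot\nabla V(\cdot-y_t).\]
Shifting $(W^0,W^1,\dot W)$ in the direction $(H_0,\dot H_0,\ddot H)$ changes $\Ec$ by $-\lambda\nabla V*H_t$. By isotropy, $-\nabla^2(V*V)(0)=\frac1d\|\nabla V\|_{L^2}^2\Id$. The force $\sqrt\alpha\,\Ec$ at the point $y_t$ thus changes by exactly $\mathsf f_t$. In other words, $\delta_{\mathsf f}\Psi$ is the Malliavin derivative of $\Psi$ in this direction. This derivative has finite moments for fixed $\alpha$, by Lemma~\ref{lem:field}.

Given $v_0$, both $H_0$ and $\dot H_0$ are deterministic, and $\ddot H$ is adapted. The duality between the Malliavin derivative and the It\^o integral~\cite[Section~1.3]{Nualart} gives
\[\E_0[\delta_{\mathsf f}\Psi]=\E_0\Big[\Psi\Big(W^0(H_0)+W^1(\dot H_0)+\int_0^{t_*}(\ddot H_s,dW_s)\Big)\Big].\]
Finally,
\[\|\ddot H_s\|_{L^2}\lesssim\alpha^{-\kappa}\big(|\ddot{\mathsf f}_s|+|v_s||\dot{\mathsf f}_s|+(|v_s|^2+|\ddot y_s|)|\mathsf f_s|\big).\]
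The conclusion follows from~\eqref{eq:mom} and the inequalities of H\"older and Burkholder.
\end{proof}

\section{Kinetic limit}\label{sec:kin}
Here we derive an approximate It\^o formula and deduce that, as long as~\eqref{H} holds, the law $f_t$ follows the Lenard--Balescu equation. For later use, we track the mean velocity over a time window along with the velocity itself. Given $0\le s<t\le t_*$ and $\ell:=t-s$, set for $u\le t$
\begin{equation}\label{eq:X}
g(u):=1\wedge\frac{t-u}\ell,\qquad X_u:=v_0+\int_0^ug(u')\ddot y_{u'}\,du'.
\end{equation}
An integration by parts shows that $X_t=(y_t-y_s)/\ell$. Define also
\[D^\alpha_u(v):=\int_0^u\Sigma(u,u',(u-u')v)\,du',\qquad b^\alpha_u(v):=\int_0^u\Rc(u,u',(u-u')v)\,du'.\]
By~\eqref{eq:SRb}, these coefficients and $\dv D^\alpha_u$ are bounded.

\begin{prop}[Approximate It\^o formula]\label{prop:ito}
Let $\Phi(u,X,v)$ be Lipschitz in $u$ and of class $C^2_b$ in $(X,v)$. Write $\nabla$ for the gradient in $(X,v)$, and $\Dc:=g(u)\nabla_X+\nabla_v$. Evaluate $\Phi$ at $(u,X_u,v_u)$. If $|v_0|\le\alpha^{-3/4}$, then
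\[\frac d{du}\E_0\Phi=\E_0\Big[\partial_u\Phi+\alpha D_u^\alpha(v_u):\Dc^2\Phi+\alpha(\dv D_u^\alpha+b_u^\alpha)(v_u)\cdot\Dc\Phi\Big]+\operatorname{Err},\]
where, for every $M<\infty$,
\[|\operatorname{Err}|\lesssim_M\alpha\big(\alpha^{1/4}+\ell^{-1}1_{u\ge s}\big)\E_0\big[|\nabla\Phi|+|\nabla^2\Phi|\big]+\alpha^2\|\nabla\Phi\|_{P'}+\alpha^M\|\Phi\|_{C^2_b}.\]
Here $P':=\frac P{P-1}$, and the term $\ell^{-1}1_{u\ge s}$ is absent if $\Phi$ does not depend on $X$.
\end{prop}

\begin{proof}
We have $\frac d{du}\Phi=\partial_u\Phi+\Dc\Phi\cdot\ddot y_u$, and the main task is to average the term containing $\Ec$.

\step1 Gaussian integration by parts.\\
Let $\mathrm D_{u'}$ be the derivative of a path functional along $G(\cdot,u')$. The Furutsu--Novikov formula reads
\begin{multline}\label{eq:Nov}
\sqrt\alpha\,\E_0[\Dc\Phi\cdot\Ec(u,y_u)]\\
=\alpha\int\!\!\int_0^u\Gamma_k(u,u')\,\E_0\Big[e^{-ik\cdot y_{u'}}\,k\cdot\mathrm D_{u'}\big(e^{ik\cdot y_u}\,k\cdot\Dc\Phi\big)\Big]du'\dbar k.
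\end{multline}
To obtain it, apply Gaussian integration by parts to $\E_0[\psi_\epsilon(x-y_u)\,\Dc\Phi\cdot\Ec(u,x)]$, where $\psi_\epsilon$ is a mollifier. Then integrate over $x$ and let $\epsilon\downarrow0$. Let $\psi$ be a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We split~\eqref{eq:Nov} using $\psi((u-u')/t_0)$.

\step2 Long lags.\\
For fixed $k$, the part with the factor $1-\psi$ equals $\alpha\,\E_0[\delta_{\mathsf f}\Psi]$, where
\[\Psi:=e^{ik\cdot y_u}\,k\cdot\Dc\Phi,\qquad\mathsf f_{u'}:=\Big(1-\psi\big(\tfrac{u-u'}{t_0}\big)\Big)\Gamma_k(u,u')\,e^{-ik\cdot y_{u'}}k.\]
This forcing is adapted. By~\eqref{eq:ker} and~\eqref{eq:mom}, its real and imaginary parts satisfy the hypotheses of Proposition~\ref{prop:ibp} on $[0,u]$, with $q=P$ and $\gamma\lesssim\alpha^{-\kappa}t_0^{1-p}$. As $|v_0|\le\alpha^{-3/4}$, long lags contribute $\lesssim\alpha^{-\kappa_2}t_0^{1-p}\|\nabla\Phi\|_{P'}$, for an absolute exponent $\kappa_2\ge0$. We now fix
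\begin{equation}\label{eq:p}
p:=10\kappa_2+21,
\end{equation}
so that this contribution is $\lesssim\alpha^2\|\nabla\Phi\|_{P'}$.

\step3 Short lags.\\
Integrating over $k$, and summing over repeated indices, the remaining part is
\[\alpha\int_0^u\psi\big(\tfrac{u-u'}{t_0}\big)\,\E_0\Big[\Sigma_{ij}\,\mathrm D_{u',j}(\Dc_i\Phi)+\partial_l\Sigma_{ij}\,G_{lj}(u,u')\,\Dc_i\Phi\Big]du',\]
where $\Sigma$ is evaluated at $(u,u',y_u-y_{u'})$. By Lemma~\ref{lem:basic}, the event $\Theta_u>\alpha^{1/4}$ has probability smaller than any power of $\alpha$. It contributes $\lesssim_M\alpha^M\|\Phi\|_{C^2_b}$. Outside this event, \eqref{eq:short} and~\eqref{eq:X} give
\begin{align*}
y_u-y_{u'}&=(u-u')v_u+O(\alpha^{1/4}),\\
G(u,u')&=(u-u')\big(\Id+O(\alpha^{1/4})\big),\\
\mathrm D_{u'}v_u&=\Id+O(\alpha^{1/4}),\\
\mathrm D_{u'}X_u&=g(u)\Id+O\big(\alpha^{1/4}+(u-u')\ell^{-1}1_{u\ge s}\big).
\end{align*}
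We insert these expansions and integrate the errors using~\eqref{eq:SRb}. We then remove the cutoff, at a cost $t_0^{3-p}\le\alpha^{1/4}$. This produces the terms with $D^\alpha_u$ and $\dv D^\alpha_u$. In the friction term of~\eqref{eq:y}, the first expansion for $u-u'\le t_0$, and~\eqref{eq:SRb} for longer lags, produce $b_u^\alpha$ with the same errors.
\end{proof}

\begin{prop}[Identification of the limit]\label{prop:lim}
For every $\eta>0$ there are $\alpha_0>0$ and $u_0<\infty$, depending on $A$ and $\eta$ but not on $t_*$, such that the following holds for $\alpha\le\alpha_0$. For $s\le t\le t_*$ and $k\in\Kc$,
\begin{equation}\label{eq:lim1}
\dist(f_t,F_{\alpha t})+\big|\chi_k(t,s)-\chi_k^{F_{\alpha t}}(t-s)\big|\le\eta.
\end{equation}
For $u_0\le t\le t_*$ and $v\in\R^d$,
\begin{equation}\label{eq:lim2}
\big(|D_t^\alpha-D[F_{\alpha t}]|+|\dv(D_t^\alpha-D[F_{\alpha t}])|+|b_t^\alpha-b[F_{\alpha t}]|\big)(v)\le\eta\jb v^{-1}.
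\end{equation}
\end{prop}

\begin{proof}
It suffices to argue along a subsequence of an arbitrary sequence $\alpha\downarrow0$, $t_*=t_*(\alpha)$, for which~\eqref{H} holds. We may assume that $\alpha t_*\to T'\le T$.

\step1 Compactness.\\
Apply Proposition~\ref{prop:ito} with $\Phi=\varphi(v)$ and integrate over $v_0$. The set $|v_0|>\alpha^{-3/4}$ has vanishing mass, so uniformly in $t\le t_*$,
\begin{equation}\label{eq:weakalpha}
\int\varphi\,(df_t-df_0)=\alpha\int_0^t\!\!\int\Big(\nabla\cdot(D_u^\alpha\nabla\varphi)+b_u^\alpha\cdot\nabla\varphi\Big)df_u\,du+o(1)\|\varphi\|_{C^2_b}.
\end{equation}
The coefficients are bounded, which gives asymptotic equicontinuity in $\tau=\alpha t$. Taking for $\varphi$ a cutoff at a large radius gives tightness. Along a subsequence, $f_{(\tau/\alpha)\wedge t_*}$ therefore converges uniformly to a weakly continuous path $(\mu_\tau)_{\tau\le T'}$ of radial probability measures.

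\step2 Convergence of the kernels.\\
For bounded lags $t-s\ge0$, \eqref{eq:fix} and~\eqref{eq:short} give
\[K_k(t,s)=\widehat f_t((t-s)k)+o(1),\qquad\chi_k(t,s)=|k|^2(t-s)\widehat f_t((t-s)k)+o(1).\]
Suppose $\alpha t\to\tau$. At bounded distance from $t$, the kernels $K$ and $\chi$ then converge to $K^{\mu_\tau}$ and $\chi^{\mu_\tau}$, uniformly in $k$. The value $R(t,s)$ only involves $\chi$ on $[s,t]$, so it converges to $R^{\mu_\tau}$.

If in addition $t\to\infty$, the bounds~\eqref{H} pass to the limit and show that $\mu_\tau$ is $A$-regular. They also give convergence of $\Gamma$ to $\Gamma^{\mu_\tau}$, by dominated convergence. Extending the kernels by zero for $\ell>t$ and interpolating with their decay, we get
\[|\Gamma_k(t,t-\ell)-\Gamma_k^{\mu_\tau}(\ell)|+|R_k(t,t-\ell)-R_k^{\mu_\tau}(\ell)|\le o(1)\jb\ell^{-4},\qquad\ell\ge0.\]
By~\eqref{eq:Bessel} and~\eqref{eq:1v}, this yields~\eqref{eq:lim2} with $\mu_\tau$ in place of $F_{\alpha t}$ and $o(1)$ in place of $\eta$.

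\step3 Conclusion.\\
Passing to the limit in~\eqref{eq:weakalpha} shows that $\mu$ solves~\eqref{eq:weak}. By Proposition~\ref{prop:wp}, $\mu=F$ on $[0,T']$; this is trivial if $T'=0$. The claims now follow from Step~2. In~\eqref{eq:lim1}, large lags are covered by~\eqref{H} and Lemma~\ref{lem:coef}(ii).
\end{proof}

\section{Decay of correlations}\label{sec:decay}
It remains to recover~\eqref{H} with a constant independent of $A$. By~\eqref{eq:rad} and~\eqref{eq:Bessel}, the relevant quantity is
\[\omega(t,s;v_0):=\big\|\jb{y_t-y_s}^{-\nu}\big\|_4.\]
We bound it by a transience argument, using an inverse power of the mean velocity as a Lyapunov function.

\begin{prop}[Dispersion]\label{prop:disp}
Let $0\le s\le t\le t_*$ and $\ell=t-s$. If $j\le2$, or if $j\le4$ and $\ell\ge1$, then
\begin{equation}\label{eq:disp}
\int\big(\alpha^{-3/4}+|v_0|\big)^j\,\omega(t,s;v_0)\,F^\circ(v_0)\,dv_0\le C_0\,\alpha^{-3j/4}\jb\ell^{-P/40}.
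\end{equation}
\end{prop}

\begin{proof}
For $\ell\le1$ it suffices to use $\omega\le1$ and (A2). We thus assume $\ell\ge1$.

\step1 A Lyapunov function.\\
Set $\mathsf A_\tau(v):=\jb vD[F_\tau](v)$. By Lemma~\ref{lem:coef} and Proposition~\ref{prop:wp}, this matrix is bounded in $C^3_b$ and Lipschitz in $\tau\in[0,T]$. Since the family $(F_\tau)_{\tau\le T}$ is tight, $d-1$ of its eigenvalues exceed some $\delta_0>0$. These bounds do not depend on $A$. The matrix $\mathsf M:=(\mathsf A+\delta_0\Id)^{-1}$ is comparable to the identity and satisfies
\[\operatorname{tr}(\mathsf{AM})\ge\nu,\qquad\mathsf{MAM}\le\mathsf M.\]
Define
\[\Phi(u,X,v):=\varrho^{-P},\qquad\varrho^2:=r^2+X\cdot\mathsf M_{\alpha u}(v)X.\]
Then $|\nabla_X^i\nabla_v^l\Phi|\le C_0\varrho^{-i}\Phi$ for $i+l\le2$, and $|\partial_u\Phi|\le C_0\alpha\Phi$. As $\nu\ge P+3$,
\[\mathsf A:\nabla_X^2\Phi=-P\varrho^{-2}\Phi\Big(\operatorname{tr}(\mathsf{AM})-(P+2)\frac{X\cdot\mathsf{MAM}X}{\varrho^2}\Big)\le-\varrho^{-2}\Phi.\]
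Use~\eqref{eq:lim2} with $\eta$ small, independently of $A$. For $u\ge u_0$ we obtain
\[D_u^\alpha:\Dc^2\Phi+(\dv D_u^\alpha+b_u^\alpha)\cdot\Dc\Phi\le\jb v^{-1}\Phi\Big(-\frac{g^2}{2\varrho^2}+C_0\frac g\varrho+C_0\Big)\le C_0\Phi.\]
For $u\le u_0$, the left-hand side is $\lesssim r^{-2}\Phi$.

\step2 Initial velocities $|v_0|\le\alpha^{-3/4}$.\\
We apply Proposition~\ref{prop:ito}. Since $\Phi\le r^{-P}$, interpolation gives
\[\|\nabla\Phi\|_{P'}\lesssim r^{-1}\,r^{-1}(\E_0\Phi)^{1/P'}\le r^{-2}(1+\E_0\Phi).\]
Taking $M$ large, we deduce
\[\frac d{du}\E_0\Phi\le\alpha\Big(C_0+Cr^{-2}\big(\alpha^{1/4}+\ell^{-1}1_{u\ge s}+1_{u\le u_0}\big)\Big)(1+\E_0\Phi).\]
The integral over $[0,t]$ of the coefficient is at most $C_0T+C\alpha^{1/20}+C(1+u_0)\alpha^{4/5}$. For small $\alpha$, Gronwall's lemma gives
\[\E_0(r+|X_t|)^{-P}\le C_0(1+|v_0|^{-P}).\]
Now $y_t-y_s=\ell X_t$, and $\jb{\ell X}^{-1}\le2(r+\ell^{-1})(r+|X|)^{-1}$. Also $r+\ell^{-1}\le C_0\ell^{-1/10}$, because $1\le\ell\le T/\alpha$. Hence
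\[\omega\le C_0(1+|v_0|^{-P/4})\,\ell^{-P/40}.\]
This is integrable against $F^\circ\in\Xc^0$, as $P/4<d/2$.

\step3 Initial velocities $|v_0|>\alpha^{-3/4}$.\\
Here $\alpha^{-2/3}\le|v_0|^{8/9}$. By~\eqref{eq:mom}, the probability that $|X_t-v_0|>\frac12|v_0|$ is smaller than any negative power of $|v_0|$. Thus $\omega\lesssim_M(\ell|v_0|)^{-\nu}+|v_0|^{-M}$ for every $M$. Since $\ell\le T/\alpha$, we get $|v_0|^4\omega\lesssim\alpha\,\ell^{-P/40}$, and~\eqref{eq:disp} follows.
\end{proof}

\begin{prop}[Closing the bootstrap]\label{prop:close}
There is $C_0$, independent of $A$, such that for $\alpha$ small enough depending on $A$, hypothesis~\eqref{H} on $[0,t_*]$ implies the same bounds with $C_0$ in place of $A$.
\end{prop}

\begin{proof}
Write $\ell=|t-s|$. We treat $K$, $\chi$, and $R$ in this order.

\step1 Bounds on $K$, and on $\chi$ for $\ell\le t_0$.\\
For $j=0$, we combine~\eqref{eq:rad}, \eqref{eq:Bessel}, and~\eqref{eq:disp} with the bound $\|G(t,s)\|_2\le C_0\ell$, which follows from~\eqref{eq:short}. This gives $C_0\jb\ell^{1-P/40}\le C_0\jb\ell^{-p}$.

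For $j=1,2$, differentiating~\eqref{eq:rad} brings at most $j$ factors $v_t$, or one factor $\ddot y_t$, as well as derivatives of $G$. By~\eqref{eq:mom}, \eqref{eq:short}, and~\eqref{eq:disp}, the result is bounded by
\[C\alpha^{-3j/4}\jb\ell^{1-P/40}\le\alpha^{-j}\jb\ell^{-p}.\]

\step2 Bounds on $\chi$ for $\ell>t_0$.\\
We trade the impulse at time $s$ for a smooth adapted forcing. Let $\psi$ be smooth, with $\psi(u)=0$ for $u\le s+1$ and $\psi(u)=1$ for $u\ge s+2$. Let $G^i$ be the $i$-th column of $G(\cdot,s)$. By~\eqref{eq:lin}, $\mathcal L(\psi G^i)=\mathsf f^i$, where
\[\mathsf f^i_u:=\ddot\psi G^i+2\dot\psi\dot G^i-\alpha\int_s^{u}\nabla\Rc(u,u',y_u-y_{u'})\big(\psi(u)-\psi(u')\big)G^i(u')\,du'.\]
This process is adapted and vanishes for $u\le s+1$. It involves $G^i$ only on $[s,s+2]$, where~\eqref{eq:short} applies. Its second derivative contains $\partial_u^3G^i$, which we compute by differentiating~\eqref{eq:lin} once. Lemma~\ref{lem:basic} then gives
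\[\|\partial_u^l\mathsf f^i_u\|_4\lesssim\alpha^{-\kappa}\jb{v_0}^l,\qquad l\le2.\]

For $j\le2$, consider the path functional $\Psi^i:=\partial_t^j[\partial_iJ_k(y_t-y_s)]$. It depends only on $y_s$ and $(y_t,\dot y_t,\ddot y_t)$. The variations $G^i$ and $\psi G^i$ both vanish at time $s$, and they agree near time $t$. By~\eqref{eq:rad}, therefore,
\[\partial_t^j\chi_k(t,s)=-\sum_{i=1}^d\E\big[\delta_{\mathsf f^i}\Psi^i\big].\]
By~\eqref{eq:Bessel} and~\eqref{eq:mom}, $\|\Psi^i\|_2\lesssim(\alpha^{-3/4}+|v_0|)^2\omega$. Proposition~\ref{prop:ibp} with $q=2$, followed by~\eqref{eq:disp} with exponent $4$, yields
\[|\partial_t^j\chi_k(t,s)|\lesssim\alpha^{-\kappa_3}\ell^{-P/40}\]
for an absolute exponent $\kappa_3\ge0$. We now fix
\begin{equation}\label{eq:P}
P:=40(p+10\kappa_3+10).
\end{equation}
As $\ell>\alpha^{-1/10}$, the last bound is at most $C\alpha\,\ell^{-p}\le\ell^{-p}$.

\step3 Bound on $R$.\\
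Consider the frozen resolvent $R^0_k(t,s):=R_k^{F_{\alpha t}}(t-s)$. By Lemma~\ref{lem:coef}(ii), $|R^0_k|\le C_0\jb\ell^{-p}$. Define the causal kernel $\mathcal N_k$ by
\[(1+R_k^0)(1+\hV\chi_k)=1+\mathcal N_k.\]
By~\eqref{H}, $|\mathcal N_k|\lesssim\jb\ell^{-p}$. By~\eqref{eq:lim1} and the continuity of $F$, this kernel tends to zero as $\alpha\downarrow0$, uniformly for bounded lags. Hence $|\mathcal N_k|\le o(1)\jb\ell^{1-p}$. Kernels bounded by a multiple of $\jb\ell^{1-p}$ form a Banach algebra. Expanding $1+R_k=(1+\mathcal N_k)^{-1}(1+R_k^0)$ in a Neumann series, we get $|R_k|\le(C_0+o(1))\jb\ell^{1-p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By (A3) and Lemma~\ref{lem:coef}(iii), $F^\circ$ is stable, and Proposition~\ref{prop:wp} provides $F$. Take $C_0\ge1$ as in Proposition~\ref{prop:close}, set $A:=2C_0$, and let $\alpha$ be small. Hypothesis~\eqref{H} holds strictly for $t_*=0$, and the quantities in it depend continuously on $t_*$. By Lemma~\ref{lem:solv} and Proposition~\ref{prop:close}, the effective system has a solution satisfying~\eqref{H} on the whole interval $[0,T/\alpha]$. Proposition~\ref{prop:dmft} shows that the empirical measure converges to $f_t$ as $n\uparrow\infty$ and then $L\uparrow\infty$. Finally, by~\eqref{eq:lim1},
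\[\lim_{\alpha\downarrow0}\;\sup_{\tau\le T}\dist(f_{\tau/\alpha},F_\tau)=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gen}]
For $0<\theta<1$, the probability density $(1-\theta)F^\circ+\theta c_d\jb v^{-d-5/2}$ satisfies (A2)--(A3), and it converges to $F^\circ$ in $\Xc^2$ as $\theta\downarrow0$. By Proposition~\ref{prop:wp}, the corresponding stable solutions exist on $[0,T]$ for small $\theta$ and converge to $F$. Apply Theorem~\ref{th:main} to each of them and take a diagonal sequence.
\end{proof}

\end{document}
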